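\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Qs}{Q^{\mathrm{src}}}
\newcommand{\Qm}{Q^{\mathrm{main}}}

\begin{document}
\title{Bids as Coins: Near-Optimal Deterministic Truthful Combinatorial
Auctions via Compression of Allocations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a combinatorial auction with $m$ items and $n$ bidders with arbitrary
monotone valuations, polynomial communication suffices to approximate the
social welfare within $O(\sqrt m)$, and the exponent $1/2$ is optimal.
Whether a \emph{deterministic truthful} mechanism can do as well has been
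open for two decades. The best published ratio is $O(m/\log m)$, and no
VCG-based mechanism does better. We present a deterministic truthful
mechanism with ratio $\sqrt m\cdot\mathrm{polylog}(mn)$ that makes
polynomially many value and demand queries. The mechanism uses allocations
requested by some of the bidders as its random seeds. When a seed turns out
to be bad, it can be reconstructed from the reports of the \emph{other}
bidders, and the allocation that it describes can then be sold truthfully.
\end{abstract}

\section{Introduction}

In a \emph{combinatorial auction}, $m$ items are divided among $n$ bidders
with private values for bundles, and the aim is to maximize the \emph{social
welfare}. For general monotone valuations, an $O(\sqrt m)$-approximation can
be found with polynomial communication~\cite{LOS02,BN09}, while a ratio of
$m^{1/2-\epsilon}$ requires exponential communication~\cite{Nis02}.
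\emph{Randomized} truthful mechanisms also achieve
$O(\sqrt m)$~\cite{LS05,DNS06}. For \emph{deterministic} truthful mechanisms
the best published ratio is $O(m/\log m)$~\cite{QW24}, barely better than
selling all items as one bundle. Closing this gap has been called the ``holy
grail'' of the area (see~\cite{DSS15}).

The main tool for designing deterministic mechanisms is the VCG
scheme~\cite{Vic61,Cla71,Gro73}, applied to a fixed range of allocations.
Mossel, Papadimitriou, Schapira and Singer~\cite{MPSS09} used a VC dimension
for partitions to bound the power of such \emph{VCG-based} mechanisms, and
asked whether bounds of this kind hold for all truthful mechanisms. For
general valuations, their approach led to a tight $\Omega(m/\log m)$ bound on
VCG-based mechanisms with polynomial communication~\cite{DSS15,QW24}, and it
has been conjectured that no deterministic truthful mechanism is better
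(see~\cite{QW24,RTWZ24}). We refute this conjecture and close the gap up to
logarithmic factors.

\begin{thm}\label{thm_main}
There is a deterministic truthful mechanism for combinatorial auctions with
monotone integer valuations whose approximation ratio is
$O(\sqrt m\,\log^{21}(2mn))$. It is individually rational and its payments
are nonnegative. It uses only value and demand queries, and its communication
is polynomial in $m$, $n$ and the bit length of the values.
\end{thm}

For $n\le 2^{m^{o(1)}}$ the ratio is $m^{1/2+o(1)}$, so the exponent is
optimal even among algorithms that ignore incentives. Truthfulness has its
standard meaning in this model: following the protocol is an ex-post Nash
equilibrium. The theorem bounds queries and communication. The auctioneer's
own computation takes exponential time, and we have not tried to optimize the
power of the logarithm.

Informally, the idea is as follows. To collect welfare $G$, we approach
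bidders one by one and offer them the unsold items at price about
$G/\sqrt m$ each. A bidder with a very high value must also be allowed to buy
everything. The difficulty is a bidder who is nearly indifferent between
these two options. Earlier buyers can influence his choice, so we must cancel
their purchases and restart. There may be many restarts, and we need a
fallback.

Our fallback is a \emph{plan}: an allocation of $O(\sqrt m)$ items, of value
$\Omega(G)$, obtained by querying some bidders. A plan can be sold by VCG
\emph{if it can be identified without consulting its own members}. We
therefore let the plan decide which other bidders are approached. Each restart
then reveals about one bit of the plan, and after $\widetilde O(\sqrt m)$
restarts the plan is known.

This is not yet enough, because each restart may waste welfare
$\sqrt m\,G$: the items just sold may block the next $\sqrt m$ bidders. So we
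approach the bidders in pseudorandom orders, whose seeds are further plans.
If an order is good, few bidders are wasted. If it is bad, there are few
buyers, and their names form a \emph{short description} of the plan that chose
the order. Proportionally fewer restarts then suffice to reveal that plan.
These two effects cancel, and the total waste is $\widetilde O(\sqrt m)\,G$.

\subsection{Related Work}

Holzman et al.~\cite{HKMT04} gave a VCG-based mechanism with ratio
$O(m/\sqrt{\log m})$, which Qiu and Weinberg~\cite{QW24} improved to
$O(m/\log m)$. Lower bounds for VCG-based mechanisms via shattering were
developed in~\cite{MPSS09,B10,DSS15}. Better deterministic ratios were known
for single-minded bidders~\cite{LOS02} and for auctions with many copies of
each item~\cite{BGN03}. Constant-factor communication separations between
truthful mechanisms and algorithms, for restricted valuations, were proved
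in~\cite{AKSW20,RTWZ24} using the menu framework of Dobzinski~\cite{Dob16}.

Near-linear lower bounds are known in two more demanding models. One requires
truthful play to be a dominant strategy of the interactive protocol, even
against behavior that is consistent with no valuation~\cite{DRV22,Qiu26}. The
other requires polynomial running time on succinctly described valuations,
without a demand oracle~\cite{DSS15,QW24}. The question for the standard model
is listed as open in~\cite{DRV22,Qiu26}.

We borrow several ideas. Splitting the bidders into groups, and combining a
fixed-price sale with an auction for the grand bundle, is the design of the
randomized mechanism of Dobzinski, Nisan and Schapira~\cite{DNS06}. Replacing
coins by other bidders' reports goes back to Aggarwal et al.~\cite{AFG05}, who
did so for digital goods. Compressing the seed of a failed execution is in the
spirit of Moser~\cite{Mos09}. The tables of Sec.~\ref{sec_tables} are standard
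random objects, related to extractor codes~\cite{TZ04}.

\subsection{Organization of the Paper}

Sec.~\ref{sec_tables} constructs the tables that replace the random choices.
Sec.~\ref{sec_compress} proves the compression lemma and uses it to handle a
single target $G$. Sec.~\ref{sec_mech} builds the mechanism and proves
Theorem~\ref{thm_main}. Open questions appear in Sec.~\ref{sec_open}.

\section{Tables in Which Few Keys Are Unlucky}\label{sec_tables}

Let $\lambda=\max\{\lambda_0,\lceil\log_2(8mn)\rceil\}$, where $\lambda_0$ is
a sufficiently large absolute constant, and put
\[
R=\lceil\sqrt m\rceil,\qquad b=6R\lambda,\qquad \nu=R\lambda^3,\qquad
N=2^{3\lambda},\qquad J=\lceil\log_2R\rceil .
\]
A \emph{key} is a string of $b$ bits. For each \emph{class} $j=0,\dots,J$
there are $\lambda^32^j$ consecutive \emph{steps}, and all the steps together
are numbered $1,\dots,K$. Note that $J+1\le\lambda$ and that
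$K,\,b+1<2^{\lambda-1}$.

\begin{defn}[tables]
A table assigns to every key:
\begin{itemize}
\item a partition of $[n]$ into a \emph{jury} and $12\lambda+2$ \emph{pools};
\item pairwise disjoint subsets of $[n]$, consisting of a \emph{pilot set}
and, for each step, a \emph{source slice} and a \emph{market slice};
\item a \emph{filter} $E_d\subseteq[n]$ for each binary string $d$ of length
at most $b+1$;
\item a linear order on $[n]$.
\end{itemize}
\end{defn}

\begin{lemma}[few keys are unlucky]\label{lem_table}
There is a table with the following properties.
\begin{enumerate}
\item[(a)] If $R\lambda^4\le u\le n$, the jury of any key and any pool of any
other key share at least $u/(4\lambda^2)$ elements of $[u]$.
\item[(b)] If $|Y|\ge R\lambda^{12}$, fewer than $\lambda^4$ keys have a pool
that contains fewer than $|Y|/(2\lambda^2)$ elements of $Y$. We call these
keys the \emph{suspects} of $Y$.
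\item[(c)] If $|Y|\ge R\lambda^{12}$, fewer than $N$ keys have a pilot set
that contains fewer than $|Y|/4$ elements of $Y$.
\item[(d)] If $|Y|\ge 2^jR\lambda^8/8$, fewer than $N$ keys have a step of
class $j$ whose source slice, or whose market slice intersected with some
filter, contains fewer than $\nu$ elements of $Y$.
\item[(e)] For every key, every $\ell\le b+1$ and every set $H$ with
$|H|>\ell$, fewer than $N$ strings $d$ of length $\ell$ satisfy
$H\subseteq E_d$.
\item[(f)] Let $a_1,\dots,a_L$ be distinct elements outside a set $Y$ with
$|Y|\ge\nu/2$, and let $B_0,\dots,B_L\subseteq Y$ have size at most $|Y|/2$.
Fewer than $N$ keys have an order in which every $y\in Y$ belongs to
$B_{s(y)}$, where $s(y)$ is the number of $a_i$ that precede $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Make all choices independently. An element joins each pool with probability
$\lambda^{-2}$, and otherwise joins the jury. It joins the pilot set with
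probability $1/2$, and each slice of class $j$ with probability
$1/(4\lambda^42^j)$; these probabilities sum to at most $1$. It joins each
filter with probability $1/2$. The order is given by uniform priorities in
$[0,1]$. We use the Chernoff bound: a sum of independent indicators with mean
$\mu$ is below $\mu/2$ with probability at most $e^{-\mu/8}$.

In (a) the mean is at least $u/(2\lambda^2)$. So (a) fails with probability at
most $13\lambda n2^{2b}e^{-R\lambda^2/16}<1/4$. In (b), a fixed set of size
$y$ has at least $\lambda^4$ suspects with probability at most
\[
\bigl(2^b\cdot13\lambda\, e^{-y/(8\lambda^2)}\bigr)^{\lambda^4}
\le e^{-y\lambda^2/16}.
\]
There are at most $2^{\lambda y}$ such sets, so (b) fails with probability
less than $1/4$.

For the remaining parts, note that among $2^\ell$ independent events of
probability at most $2^{-\ell-1}$ each, $N$ or more occur with probability at
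most $2^{-N}$. This applies directly to each instance of (e). It applies with
$\ell=b$ to each instance of (c), (d) and (f), once we bound the probability
for a single key. In (c) it is at most $e^{-|Y|/16}$. In (d) every mean is at
least $R\lambda^4/64\ge2\nu$, so it is at most $K2^{b+3}e^{-\nu/4}$. In (f),
condition on the priorities of the $a_i$, which cut $[0,1]$ into intervals of
lengths $\alpha_0,\dots,\alpha_L$. The elements $y\in Y$ then meet the
requirement independently, with probabilities
$q_y=\sum_{s:\,y\in B_s}\alpha_s$. Since $\sum_yq_y\le|Y|/2$, the AM--GM
inequality gives $\prod_yq_y\le2^{-|Y|}$. All three bounds are at most
$2^{-b-1}$.

Parts (c)--(f) have at most $(J+2)2^n+(b+2)2^{b+n}+2^{4n^2}<2^{N-2}$
instances in total, so they fail with probability less than $1/4$.
\end{proof}

We fix the lexicographically first such table. It depends only on $m$ and $n$.

\section{Compressing Allocations}\label{sec_compress}

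\subsection{Combinatorial Auctions, Weights and Plans}

\paragraph*{The model.}
Let $M$ be the set of items. Bidder $i\in[n]$ has a monotone valuation
$v_i:2^M\to\mathbb Z_{\ge0}$ with $v_i(\emptyset)=0$, and we write
$g_i=v_i(M)$. A \emph{value query} returns $v_i(S)$. A \emph{demand query}
returns a bundle of maximum profit at given item prices; each bidder breaks
ties in some fixed way, which we regard as part of his report. A procedure
\emph{examines} a bidder if it looks at any part of his report. Sets of
bidders are traversed in increasing order unless we say otherwise.

For a set $B$ of bidders and a price $p\ge0$, let
\[
Z_p(B)=\max\Bigl\{\sum_{i\in B,\,S}x_{i,S}\bigl(v_i(S)-p|S|\bigr):\ x\ge0,\
\sum_Sx_{i,S}\le1\ \ \forall i,\ \sum_{i,\,S\ni e}x_{i,S}\le1\ \ \forall e\in
M\Bigr\}.
\]
An optimal solution of polynomial support can be found with polynomially many
value and demand queries, since demand queries separate the
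dual~\cite{NS06,BN09}. The function $Z_p(B)$ is monotone and subadditive in
$B$ and nonincreasing in $p$. Also $Z_0(B)\le Z_p(B)+pm$, and the optimal
welfare satisfies $\OPT\le Z_0([n])$.

\paragraph*{Weights.}
Throughout this section we fix a \emph{threshold} $G\ge1/2$ that is a power of
two, and a set $F$ of at most $10R\lambda$ \emph{forbidden} items. Put
\[
p=G/R,\qquad C=2G,\qquad x_1=R\lambda^9G,\qquad x_2=R\lambda^{14}G .
\]
Bidder $i$ is \emph{high} if $g_i>G$, \emph{big} if $g_i>C$, and \emph{huge}
if $g_i>2C$. The \emph{weight} of a set of bidders is
\[
\wt(B)=Z_p(\{i\in B:i\text{ is not big}\})+C\cdot|\{i\in B:i\text{ is big}\}|.
\]
Weight is monotone and subadditive, and a single bidder has weight at most
$C$. For a set $X$ of items, let $u_i(X)$ be the maximum of $v_i(S)-p|S|$ over
$S\subseteq M\setminus X$. Let $D_i(X)$ be the maximizer returned by a demand
query, or $\emptyset$ if $u_i(X)=0$.

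\begin{obs}[blocked bidders are light]\label{obs_block}
Suppose that $|X|\le11R\lambda$, that no bidder in $B$ is big, and that
$u_i(X)=0$ for all but $6R$ bidders in $B$. Then
$\wt(B)\le12R\lambda C<x_1$.
\end{obs}
\begin{proof}
Every positive term of the linear program involves an item of $X$ or one of
the exceptional bidders. These terms have total mass at most $|X|+6R$, and
their coefficients are at most $C$.
\end{proof}

\begin{defn}[scans]
Let $B^-$ be $B$ without its first high bidder, if it has one. An
\emph{$x$-scan} of $B$ examines its bidders in order until the examined prefix
$P$ satisfies $\wt(P^-)\ge x$. The scan \emph{fails} if this never happens.
The set $B$ is \emph{heavy} if its $x_1$-scan succeeds.
\end{defn}

A scan examines weight at most $x+2C$. Since $B\subseteq B'$ implies
$B^-\subseteq B'^-$, a scan that succeeds on a set succeeds on every superset.

\begin{lemma}[witnesses]\label{lem_witness}
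Suppose that an $x$-scan with $x\in\{x_1,x_2\}$ succeeds with prefix $P$. Then
there are a class $j$, a set $Y\subseteq P^-$ with
$|Y|\ge2^jx/(8\lambda G)$, and a bundle $S_i$ for each $i\in Y$ who is not
big, such that $v_i(S_i)-p|S_i|>G/2^j$ and every item lies in at most
$\lambda$ of these bundles. If $x=x_2$, every set that contains at least
$|Y|/(2\lambda^2)$ elements of $Y$ is heavy.
\end{lemma}
\begin{proof}
Take an optimal solution for $\wt(P^-)$, regarding each big bidder as having
profit $C$ from the empty bundle. Terms with profit in $(0,G/2^J]$ have
nonempty bundles, so they contribute at most $pm\le x/2$. Hence for some $j$
the terms with profit in $(G/2^j,2G/2^j]$ have mass
$\mu\ge2^jx/(4\lambda G)$. Round these terms independently for each
bidder~\cite{RT87}. Fewer than $\mu/2$ bidders are chosen with probability at
most $e^{-\mu/8}$. Some item is used more than $\lambda$ times with
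probability at most $m/(\lambda+1)!\le1/8$. So $Y$ exists.

Giving mass $1/\lambda$ to each bundle shows that every $Y'\subseteq Y$ has
weight at least $|Y'|G/(2^j\lambda)$. If $B$ is as in the last claim, then
$B^-$ contains at least $|Y|/(4\lambda^2)$ elements of $Y$, and so
$\wt(B^-)\ge x_2/(32\lambda^4)\ge x_1$.
\end{proof}

The \emph{witness} of a successful scan is the first such $(j,Y)$ that can be
formed from the support of the computed solution. It depends only on $P^-$ and
on the reports of those of its bidders who are not big.

\begin{defn}[plans and proposals]
A \emph{plan} for a set $B$ of bidders is a family $T=(T_i)_{i\in B}$ of
disjoint subsets of $M\setminus F$, each of size less than $2R$, whose total
size first reaches $4R$ at the last nonempty set. We call $B$ its
\emph{source}, and the bidders with $T_i\ne\emptyset$ its \emph{members}.

The \emph{proposal} of $B$ with \emph{limit} $\theta\in\{G,C\}$ goes through
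$B$, setting $T_i=D_i(F\cup\bigcup_{l<i}T_l)$, until at least $4R$ items are
taken. It fails if it meets a bidder with $g_i>\theta$ or runs out of bidders.

A \emph{dissenter} from a plan $T$ is a bidder $i\in B$, no later than the
last member, for whom $g_i>\theta$ or $T_i\ne D_i(F\cup\bigcup_{l<i}T_l)$.
\end{defn}

The proposal equals $T$ exactly when $T$ has no dissenter. In that case its
\emph{value} $\Lambda=\sum_iv_i(T_i)$ exceeds $4Rp\ge2\theta$. By
Observation~\ref{obs_block}, a proposal examines weight $O(R\lambda G)$. A
plan consists of fewer than $6R$ item--bidder pairs, so we can and do identify
plans with distinct keys.

\subsection{Running a Market on a Plan}

\begin{defn}[markets]
A \emph{market} keeps a set $A$ of sold items and a revenue $\rho$, initially
$\emptyset$ and $0$. To \emph{call} bidder $i$ with fee $w$ and excluded set
$X$, let $D=D_i(X\cup A)$ and $u=u_i(X\cup A)-w$. We refer to
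$M\setminus(X\cup A)$ as his \emph{shelf}.
\begin{itemize}
\item If $i$ is not big, he \emph{buys} $D$ exactly when $u>0$. In that case
$D$ is added to $A$ and $w+p|D|$ is added to $\rho$.
\item If $i$ is big but not huge, and $g_i-C\le u$, he is \emph{content}. He
buys $D$, and the market is \emph{reset} to $A=D$ and $\rho=w+p|D|$.
\item Otherwise $i$ is \emph{hungry}, and the market \emph{breaks}.
\end{itemize}
The market \emph{closes} when $\rho\ge G$.
\end{defn}

Always $|A|<4R$, and $|A|<R$ until the market closes. A market is only a
simulation. Sec.~\ref{sec_mech} decides which of its sales take place.

Let $U$ be a set of at least $2R\lambda^4$ bidders. Let $U'$ consist of its
first $\lfloor|U|/2\rfloor$ bidders, and let $U_0=U\setminus U'$. Identifying
$U'$ with $\{1,\dots,|U'|\}$, each key partitions $U'$ into a jury and pools.
We name the pools $\Qs$, $\Qm$, and the \emph{signal pools} $Q_r^0,Q_r^1$ for
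$r=1,\dots,6\lambda$.

\begin{defn}[signals]
Perform an $x_1$-scan of every signal pool of a key. The key has
\emph{signal} $z\in\{0,1\}^{6\lambda}$ if, for every $r$, the scan of
$Q_r^{z_r}$ examines a big bidder and the scan of $Q_r^{1-z_r}$ does not. If
there is no such $z$, the key has no signal.
\end{defn}

\paragraph*{The run.}
The \emph{run} on a \emph{base plan} $T$ uses the pools of $T$ and a single
market. It ends at once if the market closes or breaks. All its proposals have
limit $C$, and all its calls exclude $F$ and the items of $T$.

\medskip\noindent\textbf{Phase 1.}
Let $T^0$ be the proposal of $\Qs$; if it fails, end the run. Perform an
$x_1$-scan of the intersection of $\Qm$ with the pilot set of $T^0$. Let $I$
be the prefix of $\Qm$ that ends where this scan stops, or all of $\Qm$ if the
scan fails. From now on, slices and filters are those of the key $T^0$,
intersected with $I$.

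\medskip\noindent\textbf{Phase 2.}
We keep a plan called the \emph{holder}, together with its description $d$.
Initially there is no holder and $d$ is the empty string. We also keep a set
of \emph{counted} bidders, and we stop the phase as soon as its weight exceeds
$2x_2$. For $t=1,\dots,K$, where step $t$ has class $j$:
\begin{enumerate}
\item Let $T^t$ be the proposal of source slice $t$. If it succeeds, the
\emph{guests} are the bidders of market slice $t$ who lie in $E_d$. If it
fails, there are no guests.
\item Examine and count, one by one, the bidders of market slice $t$ who are
not guests. Then call the guests with fee $G/2^j$, \emph{in the order given by
the key $T^t$}, counting each after his call.
\item If $T^t$ exists, let $a_1,\dots,a_L$ be the guests who bought, in order.
A key \emph{matches} if its order would have produced the same sequence. The
\emph{long description} of $T^t$ is a $0$ followed by its key. If fewer than
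$N$ keys match, its \emph{short description} is a $1$ followed by
$a_1,\dots,a_L$ and the rank of $T^t$ among the matching keys; this takes
$1+(L+3)\lambda$ bits. Let $d_t$ be the shortest available description, with
ties going to the long one.
\item If $T^t$ exists, and there is no holder or $|d_t|\le|d|/2$, make $T^t$
the holder and set $d=d_t$. Otherwise count the examined bidders of source
slice $t$.
\item If the holder is $T^s$ with $s<t$, let $H$ be the set of big bidders in
market slices $s+1,\dots,t$. List the strings $d'$ of length $|d|$ with
$H\subseteq E_{d'}$. If the list contains $d$ and has fewer than $N$ entries,
stop the phase and \emph{announce} $T^s$, with the \emph{message}
$(s,\,t,\,|d|,\,\text{rank of }d)$.
\end{enumerate}
Suppose that the phase ends without an announcement. Perform an $x_1$-scan and
an $x_2$-scan of $\Qm$. A key is \emph{unlucky} if it is exceptional in
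Lemma~\ref{lem_table}(d) for the witness of the first scan, or in
Lemma~\ref{lem_table}(c) for the witness of the second; a failed scan
contributes no keys. There are fewer than $2N$ unlucky keys. If $T^0$ is one
of them, announce it with the message $(0,\,\text{rank of }T^0)$. Otherwise
end the run.

\medskip\noindent\textbf{Phase 3.}
Write the message as a string $z$ of $6\lambda$ bits. For
$r=1,\dots,6\lambda$, call the bidders of $Q_r^{z_r}$ with fee $0$, now also
excluding the items of the announced plan. Move on to $r+1$ as soon as a
bidder is content. If a pool runs out first, end the run.

\medskip
The matching keys can be found by querying every guest who did not buy at each
of the $L+1$ states of the market. So a run makes polynomially many queries.

\begin{obs}\label{obs_run}
\begin{enumerate}
\item[(a)] A run calls a bidder at most once, and does not examine him before
calling him. It never calls a bidder of a source.
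\item[(b)] A run that announces $T^s$ depends on the source of $T^s$ only
through the plan $T^s$.
\item[(c)] In Phase 3 the run calls only bidders examined by the $x_1$-scan of
the current pool. It does not run out of bidders in a heavy pool.
\item[(d)] There are at most $\lambda$ holders, and a run examines weight
$O(x_2)$.
\end{enumerate}
\end{obs}
\begin{proof}
Part (a) holds because the pools are disjoint, the pilot set and the slices
are disjoint, and $\Qm$ is scanned as a whole only after all calls in it have
been made. For (b), the source of a holder is never counted, and $\Qm$ is not
scanned as a whole if a holder is announced. The source of $T^0$ is disjoint
from $\Qm$.

For (c), suppose that the scan succeeds, and that the run calls all the
scanned bidders without closing the market or meeting a big bidder. Fewer than
$R$ of them bought. The others have $u_i(X\cup A)=0$ for the current $A$, and
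$|X\cup A|\le10R\lambda+13R\le11R\lambda$. This contradicts
Observation~\ref{obs_block}.

For (d), description lengths halve from one holder to the next. Apart from the
counted bidders, the run examines $O(\lambda)$ proposals, the bidders of
$O(\lambda)$ $x_1$-scans, and the bidders of one $x_2$-scan.
\end{proof}

The next lemma is the heart of the paper.

\begin{lemma}[compression]\label{lem_compress}
Suppose that every pool of $T$ is heavy and that the run on $T$ calls every
big bidder. Then the market closes, or it breaks, or $T$ has a signal.
\end{lemma}
\begin{proof}
Assume that the market neither closes nor breaks. No source contains a big
bidder, since such a bidder would not be called. So $T^0$ exists, by
Observation~\ref{obs_block}. We claim that the run announces a plan. This is
clear if $T^0$ is unlucky. Suppose then that it is not unlucky and that Phase
2 ends without an announcement.

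First, $\wt(I)\le2x_2$. This is clear if the $x_2$-scan of $\Qm$ fails. If it
succeeds with prefix $P$, the pilot set contains a quarter of its witness. By
Lemma~\ref{lem_witness} the scan of Phase 1 then stops within $P$, so
$I\subseteq P$. All counted bidders lie in $I$, and hence all $K$ steps are
completed.

Let $(j,Y)$ be the witness of the $x_1$-scan of $\Qm$. Since $I$ is a heavy
prefix of $\Qm$, we have $Y\subseteq I$. In any proposal or call at most
$11R\lambda$ items are unavailable. They meet the bundles $S_i$ of at most
$11R\lambda^2\le\nu/4$ bidders of $Y$.

Consider a step $t$ of class $j$. Its source slice contains at least $\nu$
bidders of $Y$. If its proposal ran out of bidders, fewer than $4R$ of these
would have taken a bundle, and the bundles $S_i$ of all the others would meet
the final unavailable set. This is impossible, so $T^t$ exists. Let $L$ be the
number of buyers in the step. We show that
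\begin{equation}\label{eq_short}
|d_t|\le5\lambda L .
\end{equation}
If $L\ge\nu/2$, the long description suffices. Otherwise let $Y'$ be the set
of guests in $Y$ who did not buy. At least $\nu$ guests lie in $Y$, so
$|Y'|\ge\nu/2$. No bidder of $Y'$ is big, because the market did not break.
Let $B_s$ be the set of bidders in $Y'$ who would not buy if called just after
the $s$-th purchase of the step. A bidder of $Y'$ whose bundle $S_i$ is on his
shelf does buy, so $|B_s|\le\nu/4\le|Y'|/2$. In particular $L\ge1$. In the
order of a matching key, every $y\in Y'$ belongs to $B_{s(y)}$. By
Lemma~\ref{lem_table}(f) fewer than $N$ keys match. So the short description
is available, and \eqref{eq_short} follows.

The holder changes at most $\lambda$ times. Hence there is a block of at least
$\lambda^22^j/2$ consecutive steps of class $j$ in which it does not change.
Let $d$ be its description. In each of these steps $|d_t|>|d|/2$. By
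\eqref{eq_short}, the block contains more than $\lambda2^j|d|/20$ purchases.
Each purchase pays the fee $G/2^j$ and the market never closes. So if $h$ of
the buyers in the block are big, the block contains fewer than $(h+1)2^j$
purchases. It follows that $h>|d|$.

Consider the set $H$ at the last step of the block. Its bidders were all
called while $d$ was current, so $H\subseteq E_d$. Since $|H|\ge h>|d|$,
Lemma~\ref{lem_table}(e) shows that the holder is announced. This
contradiction proves the claim.

Let $z$ be the message. By Observation~\ref{obs_run}(c), for each $r$ the run
meets a content bidder in the scanned part of $Q_r^{z_r}$. Nobody in
$Q_r^{1-z_r}$ is called, so that pool has no big bidder. Thus $T$ has signal
$z$.
\end{proof}

\paragraph*{Decoding.}
Given a base plan $T$ and a string $z$, we recover a plan as follows. If
$z=(0,a)$, compute the unlucky keys and return the one of rank $a$. If
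$z=(s,t,\ell,a)$ with $1\le s<t\le K$:
\begin{enumerate}
\item Simulate the run on $T$ up to the beginning of step $s$.
\item Examine market slices $s,\dots,t$, one bidder at a time, and fail if
their weight exceeds $2x_2$.
\item Compute $H$, and let $d$ have rank $a$ among the strings $d'$ of length
$\ell$ with $H\subseteq E_{d'}$.
\item If $d$ is a long description, return its key. Otherwise call the bidders
that it names, in order, as in step $s$. Compute the matching keys and return
the one of the given rank.
\end{enumerate}
Here the guests of step $s$ are defined as if its proposal had succeeded. The
named bidders must be distinct guests who buy without ending the run, and no
other guest may be big. The result must be a plan for the source of $T^s$,
where $s=0$ for a message of the first kind. Decoding \emph{fails} if one of
these requirements is violated or an instruction cannot be carried out. The
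following is immediate.

\begin{obs}\label{obs_decode}
Decoding examines weight $O(x_2)$, and examines no bidder in the source of the
plan that it returns. If the run on $T$ has message $z$, then decoding $z$
returns the announced plan.
\end{obs}

\subsection{Stages}

Lemma~\ref{lem_compress} needs heavy pools. We cannot make a bidder's offer
depend on a test of his own pool, since he could manipulate the test. Instead
we test only the jury, and arrange that a light pool identifies the base plan.

\begin{defn}[approved and exposed plans]
To test a plan $T$, perform an $x_2$-scan of its jury. If it succeeds, then
for each suspect $T'\ne T$ of its witness and each pool $Q$ of $T'$, perform
an $x_1$-scan of the intersection of $Q$ with the jury of $T$. The plan is
\emph{approved} if all these scans succeed. A plan for $U_0$ is \emph{exposed}
if it is approved, has a pool that is not heavy, and has no signal.
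\end{defn}

If $T$ is approved, every pool of every other key is heavy. For suspects this
is tested, and for the rest it follows from Lemma~\ref{lem_witness}. Therefore
\begin{equation}\label{eq_unique}
\text{if a plan is exposed, no other plan is approved.}
\end{equation}
We use two procedures.
\begin{itemize}
\item \textsc{Ask} computes the proposal of $U_0$ with limit $G$ and tests it.
If it is approved, \textsc{Ask} checks whether it has a signal.
\item \textsc{Find} performs an $x_2$-scan of $U'$. If the scan succeeds, it
checks for each suspect of the witness whether it is an exposed plan.
\end{itemize}
\textsc{Find} examines nobody in $U_0$. It finds the exposed plan whenever
there is one: approval implies that the scan of $U'$ succeeds, and a key with
a pool that is not heavy is a suspect by Lemma~\ref{lem_witness}.

\begin{defn}[stages]\label{def_stage}
A \emph{full stage} on $(U,G,F)$ is of one of three kinds, which are mutually
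exclusive by \eqref{eq_unique}. It may have a distinguished plan, called its
\emph{trap}, with a limit $\theta$. The trap is \emph{live} if some member has
$g_i>\theta$ or if its value exceeds $2\theta$.
\begin{enumerate}
\item \emph{Exposed}: \textsc{Find} returns a plan $T$. The trap is $T$, with
$\theta=G$. If it is live, the stage is \emph{certified}, and its
\emph{official run} is the run on $T$.
\item \emph{Signalled}: \textsc{Ask} yields an approved plan $T$ with a signal
$z$. The stage is certified. If decoding $z$ returns a plan for the source of
$T^s$, that plan is the trap, with $\theta=C$. If the trap is live, the
official run is the run on $T$ with the trap substituted for the proposal
$T^s$. This run is ended if it is about to examine a bidder of that source.
\item \emph{Plain}: otherwise. If \textsc{Ask} yields an approved plan $T$,
the stage is certified and its official run is the run on $T$.
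\end{enumerate}
An exposed stage \emph{uses} the bidders examined by \textsc{Find}, a
signalled stage those examined by \textsc{Ask} and by decoding, and a plain
stage those examined by \textsc{Ask} and \textsc{Find}. Every stage also uses
the members of its trap and the bidders examined by its official run. A bidder
is \emph{called in the stage} if he is called by the official run or during
decoding.

A certified stage \emph{reserves} the items of its trap and the final set $A$
of its official run, where these exist; this is fewer than $10R$ items. Its
\emph{grade} is $2$ if a member of the trap has $g_i>\theta$. Otherwise the
grade is $1$ if the market of the official run breaks, and $0$ if not.
\end{defn}

The \emph{outcome} of a stage consists of its used and called bidders, its
trap, whether it is certified, its reserved items and its grade. From now on,
``member'' means a member of the trap. A \emph{giant} is a fictitious report
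with $g_i=\infty$. No procedure above needs to know anything about a huge
bidder except that he is huge, so a stage is well defined when one report is
replaced by a giant.

\begin{lemma}[locality]\label{lem_local}
\begin{enumerate}
\item[(a)] If $i$ is not used, the outcome is the same for every report of
$i$.
\item[(b)] The reports of the members do not affect the trap. As long as the
trap is live, they affect neither the official run nor any part of the outcome
other than the grade.
\item[(c)] Replacing $i$ by a giant leaves the outcome unchanged in each of
the following cases:
\begin{enumerate}
\item[(i)] $i$ is big, and is hungry whenever he is called;
\item[(ii)] $i$ is big, and in one of the two executions he is not called;
\item[(iii)] $i$ is a member, and some member has $g_l>\theta$;
\item[(iv)] $i$ is high, and in one of the two executions the stage is not
certified, no other used bidder is big, and no used bidder $l<i$ is high.
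\end{enumerate}
\end{enumerate}
\end{lemma}
\begin{proof}
In each kind of stage, the procedures whose bidders are used suffice to
establish the kind and to compute the outcome. This gives (a). These
procedures examine the members only to determine liveness and the grade. For
an exposed stage this holds because the members lie in $U_0$. For a signalled
stage, \textsc{Ask} examines only $U_0$, the jury and the signal pools, and we
use Observation~\ref{obs_decode} and the definition of the official run. This
gives (b) and (iii).

A big bidder is distinguished from a giant only in a call in which he is
content, which gives (i) and (ii). In (iv), nobody is called and $i$ is not a
member. He is the first high bidder of every scan that reaches him, so the
scan ignores his report. The proposal of $U_0$ fails if it reaches him.
Finally, no signal is found in either execution, since a signal needs more
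than one big bidder.
\end{proof}

\begin{lemma}[cost of a stage]\label{lem_cost}
A full stage uses bidders of total weight $O(R\lambda^{18}G)$. If it is not
certified and uses no high bidder, it uses at least $|U|/(12\lambda^2)$
bidders. If it is certified, it uses a bidder with $g_i>p$.
\end{lemma}
\begin{proof}
Testing a plan examines weight $O(x_2+\lambda^5x_1)=O(x_2)$, so \textsc{Find}
examines weight $O(\lambda^4x_2)$. Everything else adds $O(x_2)$. In the
second claim, either the proposal of $U_0$ runs out of bidders, or a scan
fails on a pool, on a jury, or on the intersection of a jury with a pool of
another key. That set is used in its entirety, and Lemma~\ref{lem_table}(a)
gives the bound. The last claim holds because the scanned part of the jury of
an approved plan has positive weight.
\end{proof}

We next say who may receive an offer. The \emph{honest run} of a stage is the
run on the proposal of $U_0$, if that proposal exists and is approved. In the
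following definition, ``big'' refers to all $n$ bidders, whether or not they
belong to $U$. Checking these conditions does not add to the used bidders.

\begin{defn}[eligibility]
Bidder $i$ is an \emph{eligible shopper} if the honest run calls him and every
other big bidder was called earlier in that run. The members are
\emph{eligible} if, in the official run that takes place when the trap is
live, every big non-member is called and is not huge.
\end{defn}

By Observation~\ref{obs_run}(a), whether $i$ is an eligible shopper does not
depend on his report, and neither do his shelf and fee. By
Lemma~\ref{lem_local}(b), the eligibility of the members does not depend on
their reports. A member is never an eligible shopper, since he lies in a
source.

\begin{lemma}[eligible shoppers]\label{lem_shopper}
Suppose that $i$ is an eligible shopper. Then the stage is certified, its
official run is the honest run, and $i$ is called exactly once in the stage.
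If there is a trap, it has no dissenter and its items are not on the shelf
of~$i$.
\end{lemma}
\begin{proof}
Let $T$ be the approved proposal of $U_0$. If $T$ has no signal, the stage is
plain or exposed. In the exposed case the trap is $T$, by \eqref{eq_unique}.
It is live, it has no dissenter, and all calls exclude its items.

Suppose that $T$ has signal $z$. Each pool $Q_r^{z_r}$ contains a big bidder,
who is $i$ or was called before $i$. So the honest run has message $z$, and
$i$ is called in Phase 3. Decoding therefore does not call him. By
Observation~\ref{obs_decode} the trap is the announced plan. It is thus live,
has no dissenter, and is excluded from the shelf of $i$. By
Observation~\ref{obs_run}(b), substituting it does not change the run.
\end{proof}

\begin{lemma}[certified stages can sell]\label{lem_sell}
Suppose that a stage is certified, and that every big bidder is called in it
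and is not huge. Then one of the following holds.
\begin{enumerate}
\item[(1)] The grade is $0$, the market of the honest run closes, and the
buyers whose bundles form the final set $A$ are eligible shoppers.
\item[(2)] Some eligible shopper is hungry.
\item[(3)] The trap is live and its members are eligible. Moreover, the market
of the official run does not break, or the trap has a dissenter.
\end{enumerate}
\end{lemma}
\begin{proof}
If the stage is plain, its base plan is approved, has no signal and is not
exposed. So all its pools are heavy, and by Lemma~\ref{lem_compress} the
market closes or breaks. This gives (1) or (2), respectively.

In the other two kinds of stage we claim that the official run exists and
calls every big bidder, and that it is the honest run if the trap has no
dissenter. This is immediate for an exposed stage. Consider a stage with
signal $z$. Decoding calls nobody in a signal pool, so the big bidders of the
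pools $Q_r^{z_r}$ are called by the official run. That run therefore exists
and has message $z$, so it announces the substituted plan. If $z$ names a step
$s\ge1$, the run completed step $s$, and so it called everybody whom decoding
called. If $z$ names $T^0$, decoding called nobody.
Observation~\ref{obs_run}(b) gives the rest of the claim.

So the trap is live and its members are eligible. If (3) fails, the official
run is the honest run and its market breaks. The last bidder whom it calls
satisfies (2).
\end{proof}

\section{Implications for Deterministic Mechanisms}\label{sec_mech}

\subsection{Histories and Menus}

We now perform stages with increasing thresholds. Let $\hat g_i$ be the least
power of two that is at least $g_i$, with $\hat g_i=0$ if $g_i=0$. The
\emph{level} of a stage is the largest $\hat g_i$ among the bidders it uses. A
used bidder is \emph{ordinary} if he is neither high nor a member in the stage
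that uses him. Let $\beta=O(R\lambda^{21})$ be the number given by
Lemma~\ref{lem_opt} below, and put $W_e=(6+3e)\beta$ for $e=0,1,2$.

\begin{defn}[histories]
Start with $U=[n]$. While $U\ne\emptyset$, perform the next stage $k$ as
follows, and remove the bidders it uses from $U$.
\begin{enumerate}
\item If an earlier stage is certified, let the \emph{cap} be the value of $C$
in the last such stage, and let $e$ be the grade of that stage. Otherwise the
cap is $1/2$ and $e=0$.
\item Let $G_k$ be the larger of the cap and the second largest level of an
earlier stage (counting repetitions, and $0$ if there is none). Put
$C_k=2G_k$ and $p_k=G_k/R$.
\item Let $O$ be the set of ordinary bidders so far. If $Z_0(O)<W_eG_k$, the
stage is \emph{idle} and uses the first bidder of $U$. Otherwise, if
$|U|<2R\lambda^4$, it uses all of $U$. Such stages call nobody and are not
certified.
\item In all other cases perform a full stage on $(U,G_k,F_k)$. Here $F_k$
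consists of the items reserved by the earlier certified stages $k'$ with
$C_{k'}>p_k$.
\end{enumerate}
The \emph{true history} is obtained from the actual reports. The \emph{shadow}
of $i$ is the history obtained when $i$ is replaced by a giant. The
\emph{final cap} of a history is its cap after the last stage.
\end{defn}

Thresholds never decrease, and they at least double after a certified stage.
So at most $\lambda$ stages contribute to $F_k$, and $|F_k|\le10R\lambda$ as
required. Thresholds are finite in a shadow, since only one of its stages has
infinite level. By Lemma~\ref{lem_local}(a), bidder $i$ is used in the same
stage of the true history and of his shadow, and the two agree before that
stage. We call it \emph{his} stage.

A bidder is \emph{sheltered} if he is called in his stage and is not huge in
it. Order the bidders by stage, and within a stage by index. The
\emph{champion} is the first, in this order, of the unsheltered bidders with
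the largest $\hat g_i$.

\paragraph*{The menus.}
Bidder $i$ is \emph{active} if he is an eligible shopper or an eligible member
in his stage $k$, and no stage after $k$ is certified in his shadow. All
members of a trap have the same shadow from their stage on, by
Lemma~\ref{lem_local}(b), so they are all active or all inactive. Every menu
contains the empty bundle at price $0$. The other options are as follows.

\medskip\noindent\emph{An active shopper} with fee $w$ may buy any bundle $S$
from his shelf for $w+p_k|S|$, or $M$ for $C_k$.

\medskip\noindent\emph{The active members} of a trap $T$ take part in a VCG
auction. An \emph{anchor} is a dissenter from $T$ who is not a member with
$g_l>\theta$. Member $i$ is \emph{licensed} if the market of the official run
(for a live trap) does not break, or if there is an anchor other than $i$. Put
$\varepsilon_i=i/(4n)$ and
\[
\Lambda_{-i}=\sum_{l\ne i}v_l(T_l),\qquad
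\sigma_i=\max\Bigl\{\theta,\ \max_{\text{members }l\ne i}(g_l-\varepsilon_l)
\Bigr\},\qquad
\mu_i=\max\{\sigma_i,\ \Lambda_{-i}-\theta\}.
\]
A licensed member may buy $T_i$ for $\mu_i-(\Lambda_{-i}-\theta)$, or $M$ for
$\mu_i+\varepsilon_i$. An unlicensed member may only buy $M$, for
$\sigma_i+\varepsilon_i$.

\medskip\noindent\emph{An inactive bidder} may only buy $M$. His price $\Pi_i$
is the largest of the following quantities, all evaluated in his shadow:
\begin{equation}\label{eq_price}
\begin{gathered}
G_k;\qquad\text{the final cap};\qquad 2C_k\ \text{ if $i$ is called};\\
\hat g_l\ \text{ for unsheltered $l$ before $i$};\qquad
\hat g_l/2\ \text{ for unsheltered $l$ after $i$}.
\end{gathered}
\end{equation}

\paragraph*{The mechanism.}
Each bidder receives a most profitable option from his menu and pays its
price. Ties favor the empty bundle first and $M$ last. A bundle from a shelf
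is the one returned by the demand query.

\begin{obs}\label{obs_truthful}
The menu of bidder $i$ is computed without querying him, using polynomially
many value and demand queries to the other bidders. All prices are
nonnegative.
\end{obs}
\begin{proof}
The shadow of $i$ does not depend on his report. By
Lemma~\ref{lem_local}(b), it determines whether he is a member, and of which
trap. We have seen that eligibility, shelves and fees do not depend on his
report. Whether $l\ne i$ is an anchor depends only on the trap, its source,
the parameters of the stage and the report of $l$. A history has at most $n$
stages, each of which makes polynomially many queries. A certified stage has
$G_k\le Z_0([n])$, so all numbers have polynomial bit length.
\end{proof}

Thus the mechanism is truthful and individually rational. It remains to show
that the chosen bundles are disjoint and have high welfare. We need three
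lemmas.

\begin{lemma}[the auction among members]\label{lem_vcg}
Suppose that the members of a trap are active. Their chosen bundles are
disjoint. They choose nothing unless the trap is live, and a member chooses
$M$ only if $g_i>\theta$. If alternative (3) of Lemma~\ref{lem_sell} holds,
their total value is at least $\theta$, and at least $g_i/2$ for every
member~$i$.
\end{lemma}
\begin{proof}
Give score $\theta$ to selling nothing, score $\Lambda-\theta$ to the trap,
and score $g_i-\varepsilon_i$ to member $i$. Since $\theta$ is a multiple of
$1/2$, a member's score ties with no other score. The trap is live exactly
when some score exceeds $\theta$.

A licensed member has profit $(\Lambda-\theta)-\mu_i$ from $T_i$ and profit
$(g_i-\varepsilon_i)-\mu_i$ from $M$. So he chooses $M$ exactly when his own
score is the highest. He chooses $T_i$ exactly when the score of the trap is
strictly the highest and $v_i(T_i)>0$. An unlicensed member chooses $M$
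exactly when his score exceeds $\theta$ and the scores of all other members.

Suppose that the market does not break or that an anchor exists. Then at most
one member is unlicensed. He is an anchor, so he has $g_i\le\theta$ and
chooses nothing. The choices are therefore disjoint. If a member has the
highest score, he has the largest $g_i$, it exceeds $\theta$, and he receives
$M$. If the trap has strictly the highest score, the licensed members receive
value at least $\Lambda-\theta$. This exceeds $\theta$ and every $g_i-1/4$.

Otherwise nobody is licensed, and at most one member chooses $M$. If in this
case there is a dissenter, he is a member with $g_i>\theta$. So a member with
the largest $g_i$ does choose $M$.
\end{proof}

\begin{lemma}[the champion]\label{lem_champion}
Define $\Pi_i$ by \eqref{eq_price} for every bidder $i$. Then $g_i>\Pi_i$ if
and only if, in the true history, $i$ is the champion and $g_i$ exceeds the
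final cap.
\end{lemma}
\begin{proof}
Say that $i$ \emph{leads} a history if his actual value $g_i$ exceeds all the
quantities in \eqref{eq_price}, evaluated in that history. If $i$ leads the
true history, he is the champion and $g_i$ exceeds the final cap $C$.

Conversely, let $i$ be the champion, with $g_i>C$. Then $\hat g_i\ge2C$, and
we need only check that $g_i>G_k$. An earlier stage of level at least
$\hat g_i$ must owe its level to a sheltered bidder, and so it must be the
last certified stage. Hence the second largest earlier level is at most
$\hat g_i/2$. So is the cap, and $G_k\le\hat g_i/2<g_i$.

It now suffices to show that if $i$ leads either the true history or his
shadow, all stages of the two have the same outcomes. Consider his stage $k$,
in which he is high. If he is big, then he is huge or is not called, and case
(i) or (ii) of Lemma~\ref{lem_local}(c) applies. If he is not big, then
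$\hat g_i=C_k$. In the history that he leads, stage $k$ is then not certified,
because $g_i$ exceeds the final cap. So none of its bidders is sheltered, and
case (iv) applies.

Finally, every bidder $l$ has $\hat g_l\le\hat g_i$. For unsheltered bidders
this follows from \eqref{eq_price}, and sheltered bidders have value at most
twice the final cap. So stage $k$ has the largest level in both histories, and
its level does not affect later thresholds. The later stages agree by
induction.
\end{proof}

\begin{lemma}[faithful shadows]\label{lem_faithful}
Suppose that in stage $k$ bidder $i$ is a hungry eligible shopper, or an
eligible member of a trap in which some member has $g_l>\theta$. Then a stage
after $k$ is certified in the shadow of $i$ if and only if one is certified in
the true history.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem_shopper} and cases (i) and (iii) of
Lemma~\ref{lem_local}(c), stage $k$ is certified and has the same outcome in
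both histories. By eligibility, every bidder not used in stage $k$ has
$g_l\le C_k$. So in both histories the threshold equals $C_k$ up to and
including the next certified stage, and these stages agree.
\end{proof}

\subsection{The Allocation Is Feasible}

\begin{thm}\label{thm_feasible}
The chosen bundles are pairwise disjoint.
\end{thm}
\begin{proof}
Call a bidder who chooses a nonempty bundle a \emph{winner}. By
Lemmas~\ref{lem_shopper} and~\ref{lem_vcg}, the stage of an active winner is
certified in the true history and has an official run. An active shopper who
is not hungry chooses exactly what he buys in that run.

\emph{An inactive winner.} By Lemma~\ref{lem_champion}, such a winner $i$ is
the champion and is big in every certified stage. So there is no other
inactive winner. Suppose that $l$ is an active winner. If $l$ is a shopper,
every other big bidder of his stage was called before him and was content. If
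$l$ is a member, every big non-member is called and is not huge, and $i$ is
not a member of the same trap because he is inactive. In both cases $i$ is
sheltered, a contradiction. So we may assume that all winners are active.

\emph{Two winners in the same stage.} Two members are covered by
Lemma~\ref{lem_vcg}. Let $i$ and $l$ be shoppers, with $i$ called first. Then
$i$ is not hungry, because the run continued. No bidder called after $i$ is
big, because $i$ is eligible. So $l$ is not hungry, and the bundle of $i$ is
still in $A$ when $l$ is called. Their bundles are disjoint.

Now let $i$ be a shopper and $l$ a member. By Lemma~\ref{lem_shopper} the trap
has no dissenter. So $g_l\le\theta$, and $l$ chooses $T_l$ and must be
licensed. There is no anchor, so the market does not break. Hence $i$ is not
hungry and buys from his shelf, which avoids the trap.

\emph{Two winners in different stages.} Let $i$ win in stage $k'$ and $l$ in
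stage $k>k'$. Since $i$ is eligible, every bidder used in stage $k$ has value
at most $C_{k'}\le G_k$. So $l$ does not choose $M$, and his bundle avoids
$F_k$. By Lemma~\ref{lem_cost} some bidder used in stage $k$ has value above
$p_k$. Hence $C_{k'}>p_k$, and $F_k$ contains the items reserved in stage
$k'$.

It remains to see that the bundle of $i$ is reserved. Since $i$ is active and
stage $k$ is certified, Lemma~\ref{lem_faithful} shows that $i$ is neither a
hungry shopper nor a member with $g_i>\theta$. If he is a member, he chooses
$T_i$. If he is a shopper, no reset follows his call, so his bundle lies in
the final set $A$. In both cases it is reserved.
\end{proof}

\subsection{The Approximation Ratio}

Let $G^*$ be the last threshold of the true history, let $V=\max_ig_i$, and
let $\Gamma=\max\{G^*,V\}$. The first stage is idle. Let $\Theta$ be the value
of $W_eG_k$ in the last idle stage.

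\begin{lemma}[upper bounding the optimum]\label{lem_opt}
There is a number $\beta=O(R\lambda^{21})$ such that
$Z_0([n])\le\Theta+\beta\Gamma$, whatever positive values are used for
$W_0,W_1,W_2$.
\end{lemma}
\begin{proof}
The ordinary bidders used before the last idle stage contribute less than
$\Theta$. Call stage $k$ \emph{hot} if its level exceeds $G_k$, and let $y_k$
be the larger of its level and $G_k$. Every remaining bidder is used in a hot
stage, a full stage, the last idle stage or the very last stage. By
Lemma~\ref{lem_cost}, the set $B_k$ of bidders used in any stage has weight
$O(R\lambda^{18}G_k)$. In particular it has $O(R\lambda^{18})$ big bidders,
and so $Z_{p_k}(B_k)=O(R\lambda^{18}y_k)$.

We bound the sum of $y_k$ over these stages. At most two hot stages have the
same level, since afterwards the threshold is at least that level. So the hot
stages contribute $O(V)$. Certified stages have distinct thresholds, so those
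that are not hot contribute at most $2G^*$. By Lemma~\ref{lem_cost}, every
other full stage uses at least a $1/(12\lambda^2)$ fraction of $U$. There are
thus $O(\lambda^3)$ of them, and each contributes at most $G^*$. The total is
$O(\lambda^3\Gamma)$.

Let $p^*=G^*/R$, so that $p^*\ge p_k$ for all $k$. The remaining bidders
contribute at most $p^*m+\sum_kZ_{p_k}(B_k)=O(R\lambda^{21}\Gamma)$.
\end{proof}

In particular, $\OPT\le W_2G^*+\beta\Gamma\le13\beta\Gamma$.

\begin{thm}\label{thm_welfare}
If $V>0$, the welfare of the mechanism is at least $\Gamma/4$.
\end{thm}
\begin{proof}
Let $C$ be the final cap and $i$ the champion of the true history.

Suppose first that $g_i>C$. Then $\Gamma\le\hat g_i<2g_i$. If $i$ is inactive,
he buys $M$, by Lemma~\ref{lem_champion}. If he is an active shopper in stage
$k$, he is called and unsheltered, so $g_i>2C_k$. His profit, and hence his
value, is then at least $g_i-C_k\ge g_i/2$. If he is an active member, then
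$g_i>\theta$. Indeed, he is high in his stage, by the proof of
Lemma~\ref{lem_champion}, and if that stage is signalled then it is certified
and $\theta\le C$. So the trap is live and has a dissenter, and
Lemma~\ref{lem_vcg} gives welfare at least $g_i/2$.

Suppose now that $g_i\le C$. Some stage is certified, since otherwise nobody
is sheltered and $V=g_i\le1/2$. Let $k$ be the last certified stage, so that
$C=C_k$, and let $e$ be its grade. Every bidder with $g_l>C$ is sheltered, and
must be sheltered in stage $k$. Hence $V\le2C$, all later thresholds equal
$C$, and $\Gamma\le2C=4G_k$. It suffices to show that the welfare is at least
$G_k$.

If the last idle stage comes after stage $k$, then $\Theta=W_eC$. Otherwise
$\Theta\le W_2C/2\le W_eC$. By Lemma~\ref{lem_opt},
$Z_0([n])\le(W_e+2\beta)C$. This has the following consequence:
\begin{quote}
$(*)$ If a bidder is used in stage $k$, and in his shadow that stage is
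certified with a grade larger than $e$, then no later stage of his shadow is
certified.
\end{quote}
Indeed, the ordinary bidders of a shadow have their actual reports. The first
later certified stage would therefore require
$Z_0([n])\ge W_{e+1}C=(W_e+3\beta)C$.

Now apply Lemma~\ref{lem_sell} to stage $k$.

In alternative (1) we have $e=0$. Each of the buyers is also an eligible
shopper in his shadow, where he is hungry. By Lemma~\ref{lem_shopper}, stage
$k$ is certified there with grade at least $1$. By $(*)$ all these buyers are
active. They pay $\rho\ge G_k$ in total, and their value is at least their
payment.

In alternative (2) the hungry shopper is active, by Lemma~\ref{lem_faithful}.
He is not huge, so he strictly prefers $M$ to his other options. His value for
it exceeds $C$.

In alternative (3) the members are active. If $e=2$ this follows from
Lemma~\ref{lem_faithful}. If $e<2$ it follows from $(*)$, because the grade in
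a member's shadow is $2$. By Lemma~\ref{lem_vcg} they receive value at least
$\theta\ge G_k$.
\end{proof}

The approximation ratio is therefore at most
$52\beta=O(\sqrt m\,\log^{21}(2mn))$. Together with
Observation~\ref{obs_truthful} and Theorem~\ref{thm_feasible}, this proves
Theorem~\ref{thm_main}.

\section{Discussion and Open Questions}\label{sec_open}

For general valuations and polynomial communication, determinism and
truthfulness together cost at most a polylogarithmic factor. The near-linear
communication bounds obtained by shattering arguments thus reflect a
limitation of VCG-based mechanisms, and do not extend to all truthful ones.
Several questions remain.

\begin{enumerate}
\item {\bf Removing the logarithmic factors.} Randomized truthful mechanisms
achieve $O(\sqrt m)$ for every number of bidders~\cite{DNS06}. Can a
deterministic mechanism do the same?

\item {\bf Efficient decoding.} Our auctioneer enumerates keys in order to
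list the suspect, matching and unlucky ones. Are there explicit tables that
yield the same ratio in polynomial time, given a demand oracle?

\item {\bf Restricted valuations.} Our mechanism does not improve on the known
$O(\sqrt{m/\log m})$ ratio~\cite{QW24} for submodular valuations, or for the
capped additive valuations studied in~\cite{MPSS09}. Can a deterministic
truthful polynomial-time mechanism for capped additive valuations achieve a
ratio of $m^{1/2-\epsilon}$?
\end{enumerate}

\end{document}
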